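\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cN}{\mathcal N}
\newcommand{\bH}{\mathbb H_0}
\newcommand{\bM}{\mathbb M}
\newcommand{\dd}{\mathrm d}
\newcommand{\dbar}{{\mathchar'26\mkern-12mu\mathrm d}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Correlation energies of dense jellium]{Correlation energies of dense jellium: the M\"uller constant, unrestricted corrected Hartree--Fock theory, and the lower-bound conjecture}
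\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We strengthen both of Siedentop's high-density theorems for the M\"uller and the corrected Hartree--Fock (CHF) functionals, and we make their comparison with the quantum gas unconditional. At Fermi momentum $k$, the M\"uller gain per particle over the Fermi sea is
\[
\frac3{4\pi^2}\log(4\pi k)-\frac7{8\pi^2}-\frac16+O(k^{-1}\log^3k).
\]
The CHF functional is shown to be convex, so its sharp asymptotics holds without any symmetry restriction. For periodic Coulomb jellium with $q$ spin states we prove, in the thermodynamic limit, that the quantum gain is $\frac{q(1-\log2)}{2\pi^2}\log k+O(1)$. This is the logarithm of Macke and of Gell-Mann and Brueckner. It follows that, at high density, the M\"uller energy lies below the quantum energy exactly when $q\le4$. Finally, we disprove the M\"uller lower-bound conjecture for molecules, already for $q=2$ and four electrons.
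\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction: two functionals and the quantum gas}
A density-matrix functional describes correlation by modifying the exchange term $X(\gamma)$ of Hartree--Fock theory. M\"uller~\cite{Mu} replaced it by $X(\sqrt\gamma)$. The CHF functional of Cs\'anyi and Arias~\cite{CA} uses $X(\gamma)+X(\sqrt{\gamma(1-\gamma)})$. The dense electron gas is a natural test for both, since there the correlation energy is expected to have an explicit expansion.

\subsection{What was known}
Let $e_0(k)=\frac3{10}k^2-\frac3{4\pi}k$ be the energy per particle of the Fermi sea. Siedentop~\cite[Theorems 2.1 and 2.2]{S} proved that the minima over translation-invariant, spin-symmetric states satisfy
\begin{equation}\label{eq:known}
e_0-e_{\rm M}^{\rm hom}=\frac3{4\pi^2}\log k+O(1),\qquad
e_0-e_{\rm CHF}^{\rm hom}=C_*k^2e^{-\pi^{3/2}\sqrt k}(1+o(1)),
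\end{equation}
with $C_*=12e^{-1/2-\pi^2/8}$. He left open whether the first remainder converges, and whether the second formula survives when symmetry breaking is allowed. For M\"uller's functional, symmetry breaking gains nothing because of the convexity found by Frank, Lieb, Seiringer, and Siedentop~\cite{FLSS}.

The same four authors suggested that the M\"uller energy of a molecule never exceeds its quantum energy, and they proved this for two electrons. In \cite{S} the conjecture is tested against the logarithm predicted by Macke~\cite{Ma} and by Gell-Mann and Brueckner~\cite{GB}. That test was conditional. For jellium in the thermodynamic limit, Graf and Solovej~\cite{GS} identified $e_0$ only up to an error $O(k^{1-\varepsilon})$. The correlation energy has been derived in mean-field regimes at fixed volume~\cite{HPR,BNPSS}, including the Coulomb case~\cite{CHN1,CHN2}. In the thermodynamic limit, Benedikter, Lill, Porta, and Schlein~\cite{BLPS} proved an upper bound for weak interactions with $0\le\hat V\in C_0^\infty$.

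\subsection{Results and methods}
We answer both questions about \eqref{eq:known}, prove the quantum logarithm with a bounded remainder, and disprove the conjecture.

The M\"uller constant comes from a pointwise dual problem. Convexity of CHF follows from the Wigner--Yanase theorem; its commutative case is the joint concavity of the qubit fidelity, see~\cite{Men}.

For the quantum lower bound we complete a square with cubic operators and pass to their anticommutators. This idea is due to Christiansen, Hainzl, and Nam~\cite{CHN2}, and Giacomelli, Hainzl, Nam, and Seiringer~\cite{GHNS} used it for dilute gases. Quasi-bosonic trial states, position-space bounds for pair operators, and Laplace representations of energy denominators are also established tools~\cite{BNPSS,FGHP,GHNS}. Two further ingredients make them work for unscaled jellium. The first is a scale-dependent truncation of the particle--hole pairs, which keeps the total error bounded down to the screening momentum $\sqrt k$. The second is a dipole cancellation, which controls the Coulomb tail in the trial state.

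The counterexample rests on van der Waals attraction, which M\"uller's functional misses at second order in the coupling.

\section{Common setting and main results}
We work in Hartree units with $q$ spin states and density $\rho=qk^3/(6\pi^2)$. Put $\dbar p=\dd^3p/(2\pi)^3$, $\hat v(p)=4\pi/|p|^2$, and
\[
(Vf)(p)=\int\hat v(p-p')f(p')\,\dbar p',\qquad \cX(f)=\frac12\int f\,Vf\,\dbar p\ge0 .
\]
Let $\mathcal A_k$ consist of all $n:\R^3\to[0,1]$ with $\int n\,\dbar p=k^3/(6\pi^2)$ and $\int|p|^2n\,\dbar p<\infty$. The homogeneous energies per spin component are
\[
\cE_{\rm M}(n)=\frac12\int|p|^2n\,\dbar p-\cX(\sqrt n),\qquad
\cE_{\rm CHF}(n)=\frac12\int|p|^2n\,\dbar p-\cX(n)-\cX\bigl(\sqrt{n(1-n)}\bigr),
\]
and $e_\nu^{\rm hom}(k)=6\pi^2k^{-3}\inf_{\mathcal A_k}\cE_\nu$ for $\nu\in\{{\rm M},{\rm CHF}\}$.

\begin{theorem}[The M\"uller constant]\label{thm:M}
As $k\to\infty$,
\[
\boxed{e_0(k)-e_{\rm M}^{\rm hom}(k)=\frac3{4\pi^2}\log(4\pi k)-\frac7{8\pi^2}-\frac16+O\Bigl(\frac{\log^3k}k\Bigr).}
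\]
\end{theorem}

For the unrestricted problems let $\Lambda=\R^3/L\mathbb Z^3$ and $\Gamma=(2\pi/L)\mathbb Z^3$. For an operator $A$ on $L^2(\Lambda;\mathbb C^q)$ write $Y_p(A)=\tr(Ae^{ip\cdot x}Ae^{-ip\cdot x})$. On the set of all $0\le\gamma\le1$ with $\tr\gamma=\rho L^3$ and finite kinetic energy, define
\[
\cE^L_\nu(\gamma)=\frac12\tr(-\Delta\gamma)+\frac1{2L^3}\sum_{0\ne p\in\Gamma}\hat v(p)\bigl(|\tr\gamma e^{ip\cdot x}|^2-f_{\nu,p}(\gamma)\bigr),
\]
where
\[
f_{{\rm HF},p}=Y_p(\gamma),\qquad f_{{\rm M},p}=Y_p(\sqrt\gamma),\qquad f_{{\rm CHF},p}=Y_p(\gamma)+Y_p\bigl(\sqrt{\gamma(1-\gamma)}\bigr).
\]
Set $e_\nu(k)=\liminf_{L\to\infty}(\rho L^3)^{-1}\inf\cE_\nu^L$. By \cite[Proposition 4.4]{S}, $e_{\rm M}=e_{\rm M}^{\rm hom}$.

\begin{theorem}[CHF without symmetry restriction]\label{thm:CHF}
For all $q$, $k$, and $L$, the functional $\cE^L_{\rm CHF}$ is convex, and its infimum equals the infimum over translation-invariant, spin-symmetric states. The lower limit defining $e_{\rm CHF}$ is a limit, and $e_{\rm CHF}=e^{\rm hom}_{\rm CHF}$ at every density. Consequently, as $k\to\infty$,
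\begin{equation}\label{eq:CHF}
\boxed{0\le e_0(k)-e_{\rm HF}(k)\le e_0(k)-e_{\rm CHF}(k)=C_*k^2e^{-\pi^{3/2}\sqrt k}(1+o(1)).}
\end{equation}
\end{theorem}

For unrestricted Hartree--Fock theory, Gontier, Hainzl, and Lewin~\cite{GHL} obtained the bound $k^2e^{-\sqrt{\pi k}}(1+o(1))$. Thus \eqref{eq:CHF} multiplies their exponent by $\pi$.

For the quantum problem take $N=q\,\#\{r\in\Gamma:|r|\le k\}$, so that $N/L^3\to\rho$. On $\bigwedge^NL^2(\Lambda;\mathbb C^q)$ let
\[
H=-\frac12\sum_j\Delta_j+\sum_{i<j}\frac1{L^3}\sum_{0\ne p\in\Gamma}\hat v(p)e^{ip\cdot(x_i-x_j)}.
\]
Let $e_{\rm Q}(k)$ be any limit point of $N^{-1}\inf\operatorname{spec}H$ as $L\to\infty$. All bounds below are uniform in this choice.

\begin{theorem}[The quantum logarithm]\label{thm:Q}
For every fixed $q$, as $k\to\infty$,
\[
\boxed{e_0(k)-e_{\rm Q}(k)=a_q\log k+O(1),\qquad a_q=\frac{q(1-\log2)}{2\pi^2}.}
\]
\end{theorem}

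Since $3/(2-2\log2)=4.88\ldots$, Theorems~\ref{thm:M} and \ref{thm:Q} give the following.

\begin{corollary}\label{cor}
We have $e_{\rm Q}-e_{\rm M}=\frac{3-2q(1-\log2)}{4\pi^2}\log k+O(1)$. For all large $k$, therefore, $e_{\rm M}<e_{\rm Q}$ if $q\le4$, and $e_{\rm M}>e_{\rm Q}$ if $q\ge5$.
\end{corollary}

Finally, let $q=2$ and place two nuclei of charge $Z$ in $\R^3$ at distance $R/Z$. Let $h_Z$ be the one-electron Hamiltonian and $E_{\rm Q}$ the ground-state energy of four electrons. Let $E_{\rm M}$ be the infimum, over $0\le\gamma\le1$ with $\tr\gamma=4$, of
\[
\tr(h_Z\gamma)+\frac12\iint\frac{\rho_\gamma(x)\rho_\gamma(y)}{|x-y|}\,\dd x\,\dd y-X(\sqrt\gamma),\qquad X(A)=\frac12\iint\frac{|A(x,y)|^2}{|x-y|}\,\dd x\,\dd y,
\]
where $|A(x,y)|^2$ is summed over spins. Nuclear repulsion is omitted from both energies.

\begin{theorem}[Failure of the lower-bound conjecture]\label{thm:ex}
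There are $c,R_0>0$ such that, for each $R\ge R_0$ and all sufficiently large $Z$, we have $E_{\rm M}\ge E_{\rm Q}+cR^{-6}$.
\end{theorem}

\section{The constant term of the M\"uller energy}
Let $\one_k$ be the indicator function of the Fermi ball. Its field is
\[
\sigma=V\one_k=\frac k\pi F(|p|/k),\qquad F(x)=1+\frac{1-x^2}{2x}\log\frac{x+1}{|x-1|}.
\]
We use the following facts from \cite[Sections 3, 4.1, 4.2]{S}. First,
\begin{equation}\label{eq:hardy}
\cX(f)\le C\|f\|_2\||p|f\|_2,\qquad \||p|^{-1}Vf\|_2\le2\|f\|_2 .
\end{equation}
Second, $\cX(f)=\frac1{4\pi^3}\iint rsf(r)f(s)\log\frac{r+s}{|r-s|}\,\dd r\,\dd s$ for radial $f$. Third, for large $k$ there are a radial minimizer $n=z^2$ and a number $\kappa\in[k-C,k]$ such that $Vz\le Ck$, $z=1$ for $|p|<\kappa$, and $z\le Vz/(|p|^2-\kappa^2)$ for $|p|>\kappa$.

\begin{lemma}\label{lem:XH}
This minimizer satisfies $\cX(z-\one_k)\le Ck^2\log^3k$.
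\end{lemma}
\begin{proof}
For $|p|\le2k$ we have $|z-\one_k|\le C(1+||p|-k|)^{-1}$. The radial formula bounds the Coulomb form of this part by $Ck^2\log^3k$. The remaining part $z_>=z\one_{\{|p|>2k\}}$ is at most $C|p|^{-2}Vz$. Hence $\|z_>\|_2^2\le Ck$, and $\||p|z_>\|_2^2\le Ck^3$ by \eqref{eq:hardy}. So $\cX(z_>)\le Ck^2$. Now use the triangle inequality for $\cX^{1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:M}]
Put $a=1/(2\pi)$ and $g=\frac12(|p|^2-k^2)+k\mu$, where $\frac32a\le\mu\le\frac52a$. Every $\zeta\ge0$ with $\zeta^2\in\mathcal A_k$ satisfies
\begin{equation}\label{eq:Mid}
\cE_{\rm M}(\one_k)-\cE_{\rm M}(\zeta^2)=\int\bigl[\sigma(\zeta-\one_k)-g(\zeta^2-\one_k)\bigr]\dbar p+\cX(\zeta-\one_k).
\end{equation}
Over $0\le\zeta\le1$, the integrand has the unique pointwise maximizer $\zeta_\mu=\sigma/\max\{\sigma,2g\}$. Let $\Phi(\mu)$ be the integral evaluated at $\zeta_\mu$. By dominated convergence $\Phi$ is $C^1$, and $\Phi'(\mu)=-k\int(\zeta_\mu^2-\one_k)\,\dbar p$.

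Outside the Fermi ball $2g>\sigma$, and the maximum is $\sigma^2/(4g)$. Put $x=|p|/k$ and $y=(x^2-1)/2$. We have $xF^2=1+O(y\log(2/y))$ for $y\le1$, and $xF^2=O(y^{-3/2})$ for $y\ge1$. The exterior contribution is therefore
\[
\frac{k^3}{8\pi^4}\int_0^\infty\frac{xF(x)^2}{y+\mu/k}\,\dd y=\frac{k^3}{8\pi^4}\Bigl[\log\frac k\mu+I+O\Bigl(\frac{\log^2k}k\Bigr)\Bigr],
\]
where $I=\lim_{\varepsilon\downarrow0}\bigl(\int_{1+\varepsilon}^\infty\frac{2x^2F^2}{x^2-1}\,\dd x+\log\varepsilon\bigr)$. With $\ell=\log\frac{x+1}{x-1}$,
\[
\frac{2x^2F^2}{x^2-1}=\frac{\dd}{\dd x}\Bigl[\frac{(x-1)^2(x+2)}6\ell^2-\frac{2x^2+1}3\ell+\frac{2x}3\Bigr]-\frac{4\ell}{3(x+1)}.
\]
The bracket vanishes at infinity, and $\int_1^\infty\ell\,\dd x/(x+1)=\pi^2/6$. Hence $I=\log2-\frac23-\frac{2\pi^2}9$.

Inside the ball the maximum is $(2g-\sigma)^2/(4g)$ where $2g>\sigma$, and zero elsewhere. It can be nonzero only for $k-|p|=O(1)$. There $\sigma=2ak+O(\log k)$ and $g=ks+O(1)$, with $s=\mu+|p|-k$. The interior contribution is thus
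\[
\frac{k^3}{2\pi^2}\int_a^\mu\frac{(s-a)^2}s\,\dd s+O(k^2\log k).
\]
Adding the two contributions gives, uniformly in $\mu$,
\[
\Phi(\mu)=\frac{k^3}{8\pi^4}\Bigl[\log\frac ka+I-\frac12+\frac{(\mu-2a)^2}{2a^2}\Bigr]+O(k^2\log^2k).
\]
For large $k$, the minimum of $\Phi$ is therefore attained at an interior point $\mu_*$. There $\Phi'=0$, so $\zeta_{\mu_*}^2\in\mathcal A_k$. Applying \eqref{eq:Mid} with $\mu=\mu_*$ to $\zeta_{\mu_*}$ and to $z$, we get
\[
\Phi(\mu_*)\le\cE_{\rm M}(\one_k)-\inf\cE_{\rm M}\le\Phi(\mu_*)+\cX(z-\one_k).
\]
Use Lemma~\ref{lem:XH} and multiply by $6\pi^2/k^3$.
\end{proof}

\section{Convexity of the CHF functional}
\begin{lemma}\label{lem:concave}
Let $K$ be bounded and $Y(A)=\tr(AKAK^*)$. Then $\gamma\mapsto Y(\gamma)+Y(\sqrt{\gamma(1-\gamma)})$ is concave on the trace-class operators with $0\le\gamma\le1$.
\end{lemma}
\begin{proof}
By the Wigner--Yanase theorem~\cite{WY,Li}, $T\mapsto Y(\sqrt T)$ is concave on nonnegative trace-class operators. It is homogeneous of degree one, so it is also superadditive. Let $\gamma=t_0\gamma_0+t_1\gamma_1$ be a convex combination, and put $A=\sqrt{t_0t_1}(\gamma_1-\gamma_0)$. Then
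\[
\gamma(1-\gamma)=\sum_it_i\gamma_i(1-\gamma_i)+A^2,\qquad Y(\gamma)=\sum_it_iY(\gamma_i)-Y(A).
\]
Superadditivity gives
\[
Y\bigl(\sqrt{\gamma(1-\gamma)}\bigr)\ge\sum_it_iY\bigl(\sqrt{\gamma_i(1-\gamma_i)}\bigr)+Y(|A|).
\]
If $\alpha_i$ are the eigenvalues of $A$, then in its eigenbasis
\[
Y(|A|)-Y(A)=\sum_{i,j}(|\alpha_i\alpha_j|-\alpha_i\alpha_j)|K_{ij}|^2\ge0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:CHF}]
Convexity follows from Lemma~\ref{lem:concave}. The passage to the homogeneous problem adapts the M\"uller argument of \cite[Proposition 4.4]{S}.

Let $\bar\gamma$ be the average of $\gamma$ over translations and $\mathrm U(q)$ rotations. It is a Fourier multiplier $n_L$ with the same kinetic energy as $\gamma$ and no direct term. Each $f_{{\rm CHF},p}$ is invariant and concave. It is also continuous in trace norm, because $\|\sqrt T-\sqrt{T'}\|_{\rm HS}^2\le\|T-T'\|_1$. Hence $0\le f_{{\rm CHF},p}(\gamma)\le f_{{\rm CHF},p}(\bar\gamma)$, and $\cE^L_{\rm CHF}(\gamma)\ge\cE^L_{\rm CHF}(\bar\gamma)$.

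Extend functions $\zeta$ on $\Gamma$ to step functions on the cubes centered at lattice points. For $j\in\mathbb Z^3$, the mean of $|x-y|^{-2}$ over two unit cubes at offset $j$ is finite, and equals $|j|^{-2}+O(|j|^{-4})$ for $j\ne0$. These errors are summable, so
\[
\Bigl|\frac1{2L^6}\sum_{p\ne0}\sum_{r\in\Gamma}\hat v(p)\zeta(r)\zeta(r-p)-\cX(\zeta)\Bigr|\le\frac CL\|\zeta\|_2^2 .
\]
Apply this to $n_L$ and to $\sqrt{n_L(1-n_L)}$. The kinetic terms agree up to $O(L^{-2})$. Thus $n_L\in\mathcal A_k$ and
\[
(qL^3)^{-1}\cE^L_{\rm CHF}(\bar\gamma)=\cE_{\rm CHF}(n_L)+O_k(L^{-1}).
\]
This proves finiteness and the lower bound $e_{\rm CHF}\ge e_{\rm CHF}^{\rm hom}$.

Conversely, let $n_L$ be the cube averages of a given $n\in\mathcal A_k$. Then $n_L\to n$ in $L^1$, and the kinetic energies converge. So $n_L$ and $\sqrt{n_L(1-n_L)}$ converge in $L^2$, and their Coulomb forms converge by \eqref{eq:hardy}. This gives the matching bound on the upper limit.

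The choice $n=\one_k$ shows in the same way that $e_{\rm HF}\le e_0$. Since $\cE^L_{\rm CHF}\le\cE^L_{\rm HF}$, formula \eqref{eq:CHF} follows from \eqref{eq:known}.
\end{proof}

\section{Particle--hole pairs: estimates uniform in the volume}\label{sec:pairs}
In Sections~\ref{sec:pairs}--\ref{sec:upper}, $k$ is large and $L$ is large depending on $k$. Constants $C,c>0$ depend only on $q$. In particular $N\asymp k^3L^3$.

The letters $r,h,m$ denote modes, each consisting of a momentum in $\Gamma$ and a spin. The mode $r+p$ has the same spin as $r$. Let $B$ be the set of modes with $|r|\le k$, and let $\Omega$ be their Slater determinant. Then $\av{\Omega,H\Omega}/N\to e_0(k)$. In terms of the usual annihilation operators $a_r$, put $c_r=a_r^*$ for $r\in B$ and $c_r=a_r$ otherwise. Define
\[
n_r=c_r^*c_r,\qquad \cN=\sum_rn_r,\qquad e_r=\tfrac12\bigl||r|^2-k^2\bigr|,\qquad \bH=\sum_re_rn_r .
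\]
On the $N$-particle space, the kinetic energy equals its value in $\Omega$ plus $\bH$. Throughout, $\Psi$ is a normalized finite linear combination of plane-wave determinants, and $\av A=\av{\Psi,A\Psi}$. Such vectors span a form core for $H$.

\subsection{Algebraic identities}
For $p\ne0$ let $\rho_p=\sum_ra_r^*a_{r+p}$ and $B_p=\{h\in B:h+p\notin B\}$. The Fourier mode $p$ contributes $\frac1{2L^3}\hat v(p)(\rho_p^*\rho_p-N)$ to $H$, and $\|\rho_p\Omega\|^2=\#B_p$.

\begin{lemma}\label{lem:rho}
Choose subsets $A_p\subset B_p$. Put $b_p=\sum_{h\in A_p}c_hc_{h+p}$ and $D_p=\rho_p-b_p-b_{-p}^*$. After summation over $p$ against any even summable weight, $\|\rho_p\Psi\|^2$ may be replaced by
\[
\sum_{h\in A_p}\av{1-n_h-n_{h+p}}+2\re\av{b_pb_{-p}}+\|(D_p+2b_p)\Psi\|^2-2\|b_p\Psi\|^2 .
\]
\end{lemma}
\begin{proof}
Expand the square and use
\[
D_p^*=D_{-p},\qquad [b_p,b_p^*]=\sum_{h\in A_p}(1-n_h-n_{h+p}),\qquad [b_{-p},D_p]=0 .
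\]
For the last relation, note that $a_h^*a_{h-p}$ commutes with every term of $\rho_p$ except its own adjoint. If $h\in A_{-p}$, that term is absent from $D_p$.
\end{proof}

Let $A$ be a homogeneous polynomial in the $c_r$. Write $A=c_r\partial_rA+\tilde A$, where neither $\partial_rA$ nor $\tilde A$ contains $c_r$. For a set $I$ of modes, let $\partial_I$ be the iterated derivative in a fixed order, and put
\[
\|\partial^jA\Psi\|^2=\sum_{|I|=j}\|\partial_IA\Psi\|^2 .
\]
If $A$ and $A'$ both have degree $d$, Wick's formula reads
\[
AA'^*=\sum_I(-1)^{d-|I|}(\partial_IA')^*\partial_IA .
\]
It is checked on monomials using $c_rc_r^*=1-n_r$.

Let $A,S$ be quartic, let $\omega_r\ge0$, and put $\omega_I=\sum_{r\in I}\omega_r$. Apply Wick's formula to $A,S$, and then to $A=A'=\partial_rS$, dropping the negative terms. This gives
\begin{align}
\bigl|\av{[A,S^*]}-\av{\Omega,AS^*\Omega}\bigr|&\le\sum_{j=1}^3\|\partial^jA\Psi\|\,\|\partial^jS\Psi\|,\label{eq:comm}\\
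\sum_r\omega_r\|(\partial_rS)^*\Psi\|^2&\le\sum_{|I|=4}\omega_I|\partial_IS|^2+\sum_{r,m}\omega_r\|\partial_m\partial_rS\Psi\|^2.\label{eq:anti}
\end{align}

\subsection{Dyadic blocks}
A \emph{symbol} is a function of momentum that is bounded by one. For symbols $f$ supported in $B$ and $g$ supported outside $B$, put
\[
b_p[f,g]=\sum_hf(h)g(h+p)c_hc_{h+p}.
\]
A \emph{block of scale} $P\ge1$ is an operator
\[
W=\frac1{2L^3}\sum_{|p|\le2P}w(p)\,b_p[f,g]\,b_{-p}[f',g'],\qquad |w|\le4\pi P^{-2}.
\]
Let $\cN'$ be the sum of the $n_r$ over a set that contains the support of $f$ or of $g$, and also the support of $f'$ or of $g'$. Put
\[
\nu_P=k^2P+P^3,\qquad \Theta=P^{-2}\nu_P\av{\cN'}^{1/2}+(\nu_P/P)^{1/2}\av\cN^{1/2}.
\]

\begin{lemma}[Block estimates]\label{lem:block}
For $j=1,2,3$,
\begin{equation}\label{eq:block}
L^{-3}\sum_{|p|\le2P}\|b_p[f,g]\Psi\|^2\le C\nu_P\av{\cN'},\qquad \|\partial^jW\Psi\|\le C\Theta .
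\end{equation}
Suppose that $\omega\ge0$ is a function of momentum with $\omega\ge E>0$ on the support of $f$ or of $g$. Let $S$ be the quartic polynomial with coefficients $\partial_IW/\omega_I$. Then
\begin{equation}\label{eq:blockS}
\|\partial^jS\Psi\|\le C\Theta/E,\qquad \Bigl(\sum_{r,m}\omega_r\|\partial_m\partial_rS\Psi\|^2\Bigr)^{1/2}\le C\Theta/\sqrt E .
\end{equation}
\end{lemma}
\begin{proof}
Only modes within distance $2P$ of the Fermi sphere occur, and there are at most $C\nu_PL^3$ of them. Restrict all symbols to this shell. For each spin $s$, define
\[
c_s(f,x)=L^{-3/2}\sum_{r\text{ of spin }s}f(r)e^{\pm ir\cdot x}c_r,
\]
with the minus sign in $B$ and the plus sign outside. Then
\[
\|c_s(f,x)\|^2\le C\nu_P,\qquad \sum_s\int\|c_s(f,x)\Psi\|^2\,\dd x=\sum_r|f(r)|^2\av{n_r}.
\]
Moreover,
\[
b(x):=\sum_sc_s(f,x)c_s(g,x)=L^{-3}\sum_pe^{ip\cdot x}b_p[f,g].
\]
Let the factor counted by $\cN'$ act on $\Psi$, and bound the other factor in norm. Parseval's identity then gives the first estimate.

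Define $b'(y)$ in the same way from $f',g'$. With $\check w(x)=L^{-3}\sum_{|p|\le2P}w(p)e^{-ip\cdot x}$ and $\phi=\check w*b'$, we have
\begin{equation}\label{eq:xspace}
W=\frac12\iint\check w(x-y)b(x)b'(y)\,\dd x\,\dd y=\frac12\int b(x)\phi(x)\,\dd x .
\end{equation}
Here $\|\check w\|_2^2\le C/P$, and the first estimate gives $\int\|\phi(x)\Psi\|^2\dd x\le CP^{-4}\nu_P\av{\cN'}$.

By Leibniz's rule, $\partial_IW$ is a sum of boundedly many terms, one for each way of removing factors from the four fields. Up to the symmetry between $b$ and $b'$, their contributions to $\|\partial^jW\Psi\|^2$ are as follows.
\begin{itemize}
\item One factor is removed from $b$. Parseval's identity in $x$ gives at most
\[
C\sum_s\int\|c_s(\cdot,x)\phi(x)\Psi\|^2\dd x\le CP^{-4}\nu_P^2\av{\cN'}.
\]
\item Both factors are removed from $b$. This gives at most
\[
CL^{-6}\sum_p|w(p)|^2\,\#B_p\,\|b_{-p}[f',g']\Psi\|^2\le CP^{-4}\nu_P^2\av{\cN'}.
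\]
\item One factor is removed from each of $b$ and $b'$. Parseval's identity in $x$ and $y$ gives at most
\[
C\sum_{s,s'}\iint|\check w(x-y)|^2\|c_s(\cdot,x)c_{s'}(\cdot,y)\Psi\|^2\dd x\,\dd y\le CP^{-1}\nu_P\av\cN .
\]
\item Three factors are removed, leaving a single $c_m$ from $b$. For given $m$ and $p$ there are $\#B_{-p}$ choices of the other pair. This gives at most $CL^{-6}\sum_p|w(p)|^2\,\#B_{-p}\av\cN\le CP^{-1}\nu_P\av\cN$.
\end{itemize}
This proves \eqref{eq:block}.

Next, $S=\int_0^\infty W^t\,\dd t$, where $W^t$ is obtained by multiplying all four symbols by $e^{-t\omega}$. Since $e^{tE}W^t$ is a block, the first bound in \eqref{eq:blockS} follows. For the second, absorb $\omega_r^{1/2}$ into the symbol of the field from which $c_r$ is removed, using $\omega^{1/2}e^{-t\omega/2}\le t^{-1/2}$. The estimates above then give $Ct^{-1/2}e^{-tE/2}\Theta$, which we integrate over $t$.
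\end{proof}

\subsection{The second-order integral}
Consider
\[
W=\frac1{2L^3}\sum_p\sum_{h\in B_p}\sum_{h'\in B_{-p}}w(p,h,h')\,c_hc_{h+p}c_{h'}c_{h'-p},
\]
with real coefficients satisfying $w(p,h,h')=w(-p,h',h)$. Let $W'$ be a second such operator with coefficients $w'$. Collecting equal monomials gives
\begin{equation}\label{eq:second}
\sum_{|I|=4}\frac{\partial_IW\,\partial_IW'}{\omega_I}=\frac1{2L^6}\sum_{p,h,h'}\frac{w\,(w'-w'_{\rm ex})}{\omega_h+\omega_{h+p}+\omega_{h'}+\omega_{h'-p}} .
\end{equation}
Here $w'_{\rm ex}=w'(p',h,h')$ with $p'=h'-h-p$ if $h$ and $h'$ have equal spin, and $w'_{\rm ex}=0$ otherwise.

In integrals, $B_p$ denotes the corresponding subset of $\R^3$. Put
\[
\lambda=e_h+e_{h+p},\qquad \lambda'=e_{h'}+e_{h'-p},\qquad J(p)=\int_{B_p}\int_{B_{-p}}\frac{\dbar h'\,\dbar h}{\lambda+\lambda'} .
\]

\begin{lemma}\label{lem:phase}
The image of $\dbar h$ on $B_p$ under $h\mapsto(e_h,e_{h+p})$ has density at most $(4\pi^2|p|)^{-1}$. Moreover,
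\begin{equation}\label{eq:lune}
\int_{B_p}\dbar h\le Ck^2\min\{|p|,k\},\qquad \int_{B_p}\frac{\dbar h}\lambda\le Ck .
\end{equation}
For $0<\delta\le k/8\le R\le\infty$,
\begin{equation}\label{eq:log}
\frac{q^2}2\int_{\delta\le|p|\le R}\hat v(p)^2J(p)\,\dbar p=2\rho a_q\log\frac k\delta+O(k^3).
\end{equation}
Finally, the exchange integral satisfies
\begin{equation}\label{eq:exch}
\int_{|p|\le3k}\int_{B_p}\int_{B_{-p}}\one_{\{|p'|\le3k\}}\frac{\hat v(p)\hat v(p')}{\lambda+\lambda'}\,\dbar h'\,\dbar h\,\dbar p\le Ck^3 .
\end{equation}
\end{lemma}
\begin{proof}
In bipolar coordinates, $\dbar h=(4\pi^2|p|)^{-1}\dd e_h\,\dd e_{h+p}$ on the region where $|h|$, $|h+p|$, and $|p|$ form a triangle. This region lies in $\{\lambda\le k|p|+|p|^2/2\}$. For $|p|\le k$ it contains $\{\lambda\le k|p|-|p|^2/2\}$. For $|p|\ge4k$ we have $\lambda\ge|p|^2/4$. These facts give \eqref{eq:lune}, and hence $J\le Ck^3\min\{|p|,k\}$.

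Since $\int_0^1\int_0^1\frac{xy}{x+y}\,\dd x\,\dd y=\frac23(1-\log2)$, they also give
\[
J(p)=\frac{1-\log2}{24\pi^4}\,k^3|p|\,\bigl(1+O(|p|/k)\bigr)\qquad(|p|\le k).
\]
This implies \eqref{eq:log}.

In \eqref{eq:exch}, the symmetry $p\leftrightarrow p'$ lets us assume $|p'|\ge|p|$. The variable $h'$ lies in a shell of thickness $|p|$. That shell meets any ball of radius $s\ge|p|$ in volume at most $Cs^2|p|$. So the $h'$-integral of $\hat v(p')$ is at most $C|p|\log(6k/|p|)$. Now use \eqref{eq:lune} and integrate over $p$.
\end{proof}

\section{The quantum logarithm: the lower bound}\label{sec:lower}
Let $\delta=M\sqrt k$. The number $M\ge1$ will be fixed at the end; constants do not depend on it, and $k$ is large in terms of $M$. Let $P$ run over $\delta,2\delta,4\delta,\dots$, and put
\[
E_P=k\delta\,(\delta/P)^{1/2},\qquad \omega_r=e_r+k,\qquad \bM=\sum_r\min\{\omega_r,k\delta\}\,n_r .
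\]
The operator $\cN_P=\sum_{\omega_r\ge E_P}n_r$ satisfies $\cN_P\le\bM/E_P$, and
\begin{equation}\label{eq:sum}
\sum_P\frac{k^2}{PE_P}\le CM^{-2}.
\end{equation}
Split $\hat v=\hat v_1+\hat v_2+\hat v_3$, where
\[
\hat v_1=\frac{4\pi}{|p|^2}-\frac{4\pi}{|p|^2+k^2},\qquad \hat v_2=\frac{4\pi}{|p|^2+k^2}-\frac{4\pi}{|p|^2+k^4},\qquad \hat v_3=\frac{4\pi}{|p|^2+k^4}.
\]
Let $\Delta_i$ be the expectation of the $i$th interaction in $\Psi$ minus its expectation in $\Omega$.

\subsection{The short-range parts}
Restoring the zero modes of $\hat v_2$ and $\hat v_3$ does not change $\Delta_2$ or $\Delta_3$. The periodic potentials $v_2$ and $v_3$ are then pointwise nonnegative. Hence
\[
\Delta_3\ge-\frac{\hat v_3(0)N^2}{2L^3}\ge-CN .
\]

For $v_2$, suppress spin indices and write $a_x=d_x^*+t_x$, with $d_x=c(\one_B,x)$ and $t_x=c(\one_{B^c},x)$. Then $\|d_x\|^2\le Ck^3$, while $\|v_2\|_1\le4\pi/k^2$. Dropping a square gives
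\[
(a_ya_x)^*a_ya_x\ge d_xd_yd_y^*d_x^*+\bigl[d_xd_y(t_yd_x^*+d_y^*t_x+t_yt_x)+\text{h.c.}\bigr].
\]
Integrate against $\frac12v_2(x-y)$ and normal order.

The first term gives the expectation in $\Omega$, a nonnegative quartic term, and quadratic terms bounded by $Ck^3\|v_2\|_1\av\cN\le Ck\av\cN$.

In the terms with a single $t$, the contractions integrate to zero. Indeed, translation invariance would force one momentum to lie both inside and outside $B$. What remains has the form
\[
|\av{d_x\Psi,d_xd_yt_y\Psi}|\le Ck^3\|d_x\Psi\|\,\|t_y\Psi\|,
\]
which again contributes at most $Ck\av\cN$.

Since $d_xd_yt_yt_x=d_xt_xd_yt_y$, we conclude that
\begin{equation}\label{eq:D2}
\Delta_2\ge2\re\av{W_2}-Ck\av\cN,\qquad W_2=\frac1{2L^3}\sum_p\hat v_2(p)\,b_p[\one_B,\one_{B^c}]\,b_{-p}[\one_B,\one_{B^c}].
\end{equation}

\subsection{The long-range part}
Apply Lemma~\ref{lem:rho} with $A_p=\emptyset$ for $|p|<\delta$, and
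\[
A_p=\{h\in B_p:\max\{\omega_h,\omega_{h+p}\}\ge E_P\}\qquad(P\le|p|<2P).
\]
Then $b_p$ is a sum of two operators $b_p[f,g]$, each with one symbol supported in $\{\omega\ge E_P\}$. For $P>4k$ we have $\omega_{h+p}\ge P^2/4$, so $A_p=B_p$.

By Lemma~\ref{lem:phase}, the omitted pairs cost
\[
\frac1{2L^3}\sum_p\hat v_1(p)\,\#(B_p\setminus A_p)\le CL^3\Bigl(k^2\delta^2+\sum_PE_P^2\Bigr)\le CM^2N .
\]
The terms $n_h+n_{h+p}$ cost at most $Ck\av\cN$, because $L^{-3}\sum_p\hat v_1(p)\le Ck$. By \eqref{eq:block}, \eqref{eq:sum}, and $\hat v_1\le4\pi k^2|p|^{-4}$,
\[
L^{-3}\sum_p\hat v_1(p)\|b_p\Psi\|^2\le C\sum_{P\le4k}\frac{k^2}P\av{\cN_P}+C\sum_{P>4k}\frac{k^2}P\av\cN\le CM^{-2}\av\bM+Ck\av\cN .
\]
We drop $\|(D_p+2b_p)\Psi\|^2$. With $W_1=\frac1{2L^3}\sum_p\hat v_1(p)b_pb_{-p}$, we obtain
\begin{equation}\label{eq:D1}
\Delta_1\ge2\re\av{W_1}-CM^{-2}\av\bM-Ck\av\cN-CM^2N .
\end{equation}

\subsection{Completion of the square}
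Let $W=W_1+W_2$. We may omit all sufficiently large $P$, depending on $\Psi$, without changing $\av W$. Put
\[
\omega'_r=\omega_r-\tfrac12\min\{\omega_r,k\delta\}\ge\tfrac12\omega_r,\qquad \mathbb K=\sum_r\omega_r'n_r=\bH+k\cN-\tfrac12\bM .
\]
Let $S$ have the coefficients $\partial_IW/\omega'_I$, so that $W=\sum_r\omega_r'c_r\partial_rS$. Expand $\sum_r\omega_r'\|(c_r-(\partial_rS)^*)\Psi\|^2\ge0$ and use \eqref{eq:anti}. This gives
\begin{equation}\label{eq:sos}
\av{\mathbb K}+2\re\av W\ge-E^{(2)}-\sum_{r,m}\omega'_r\|\partial_m\partial_rS\Psi\|^2,\qquad E^{(2)}=\sum_{|I|=4}\frac{|\partial_IW|^2}{\omega'_I}.
\end{equation}
We bound the square root of the last sum by \eqref{eq:blockS} and the triangle inequality. There are three kinds of blocks.
\begin{itemize}
\item For $P\le4k$, the corresponding part of $W_1$ consists of four blocks with $E=E_P/2$ and $\cN'=\cN_P$. Since $E_P\ge k^{5/4}/2$, they contribute in total at most
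\[
C\sum_{P\le4k}\Bigl(\frac{k^2}{PE_P}\av\bM^{1/2}+\frac k{\sqrt{E_P}}\av\cN^{1/2}\Bigr)\le CM^{-2}\av\bM^{1/2}+C\av{k\cN}^{1/2}.
\]
\item The part of $W_2$ below the first scale $P>4k$ is a bounded multiple of one block of scale $4k$, with $E=k/2$. It contributes at most $C\av{k\cN}^{1/2}$.
\item For $P>4k$, the corresponding part of $W$ is $\min\{1,k^4/P^2\}$ times a block with $E=P^2/8$ and $\Theta\le CP\av\cN^{1/2}$. These parts contribute in total at most $C\av\cN^{1/2}\log k$.
\end{itemize}
Combining this with \eqref{eq:D2}--\eqref{eq:sos}, we find
\[
\av H-\av{\Omega,H\Omega}\ge-E^{(2)}+\bigl(\tfrac12-CM^{-2}\bigr)\av\bM-Ck\av\cN-CM^2N .
\]
Fix $M$ so that $CM^{-2}\le\frac14$. In $\frac14\bM-Ck\cN$, only modes with $\omega_r\le4Ck$ can have a negative coefficient. There are $O(k^2L^3)$ of them, so this operator is at least $-C'N$.

It remains to bound $E^{(2)}$. The coefficients of $W$ satisfy $0\le w\le\hat v(p)$, and $w\le4\pi/k^2$ for $|p|<\delta$. Hence the exchange term in \eqref{eq:second} can be dropped, and the resulting bound does not depend on $\Psi$. With $s=\lambda+\lambda'$ we have $\omega'_I\ge\max\{s/2,\,s-2k\delta\}$, and therefore
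\[
\frac1{\omega_I'}\le\min\Bigl\{\frac2s,\ \frac1s+\frac{4k\delta}{\lambda\lambda'}\Bigr\}.
\]
The Riemann sums converge as $L\to\infty$, because $\omega'\ge k/2$. Lemma~\ref{lem:phase} then gives
\[
\limsup_{L\to\infty}\frac{E^{(2)}}{L^3}\le\frac{q^2}2\int_{|p|\ge\delta}\hat v^2\,(J+Ck^3\delta)\,\dbar p+\frac C{k^4}\int_{|p|<\delta}J\,\dbar p\le\rho a_q\log k+Ck^3 .
\]
Thus $e_{\rm Q}\ge e_0-a_q\log k-C$.

\section{The quantum logarithm: a matching trial state}\label{sec:upper}
\subsection{Construction}
Now let $\delta=\sqrt k$. For $P=2^j\delta\le k/8$, $j\ge0$, put
\[
\delta_P=\delta^{1/4}P^{3/4},\qquad \eta_P=k^2P\delta_P^{-2}=k^{3/2}(\delta/P)^{1/2}.
\]
Choose smooth radial functions $0\le\chi_P\le1$ with the following properties. They are supported in $\delta_P\le||r|-k|\le3P$, they equal one for $2\delta_P\le||r|-k|\le2P$, and $|\partial^\alpha\chi_P|\le C\delta_P^{-|\alpha|}$ for $|\alpha|\le3$.

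Let $U_P$ be the block with $w=\hat v\one_{\{P\le|p|<2P\}}$ whose symbols are the restrictions of $\chi_P$ to $B$ and to $B^c$. Let $S_P$ have the coefficients $\partial_IU_P/e_I$. Put
\[
U=\sum_PU_P,\qquad S=\sum_PS_P,\qquad \Psi_\tau=e^{\tau(S-S^*)}\Omega\quad(0\le\tau\le1).
\]
Then $[S,\bH]=U$. The state $\Psi_\tau$ has $N$ particles, and its excitations lie in $\delta\le||r|-k|\le k/2$. We write $\av\cdot_\tau$ for expectations in it.

Use Lemma~\ref{lem:rho} with $A_p=B_p$. Momentum transfers $|p|>3k$ have zero expectation in $\Psi_\tau$, and $b_p\Psi_\tau=0$ for $|p|<\delta$. Define
\[
\|A\Psi\|_v^2=L^{-3}\sum_{0<|p|\le3k}\hat v(p)\|A_p\Psi\|^2,\qquad W=\frac1{2L^3}\sum_{\delta\le|p|\le3k}\hat v(p)b_pb_{-p}.
\]
Then
\begin{equation}\label{eq:up}
\av H_1-\av{\Omega,H\Omega}\le\av\bH_1+2\re\av W_1+3\|b\Psi_1\|_v^2+\|D\Psi_1\|_v^2 .
\end{equation}

\subsection{The main terms}
Apply Lemma~\ref{lem:block} with $\cN'=\cN$ and $E=k\delta_P/2$. For $j=1,2,3$ it gives
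\begin{equation}\label{eq:derivs}
\|\partial^jS_P\Psi\|\le\frac{Ck}{P\delta_P}\av\cN^{1/2},\qquad \|\partial^jU\Psi\|+\|\partial^jW\Psi\|\le Ck^{3/2}\av\cN^{1/2}.
\end{equation}
In particular $\|\partial^jS\Psi\|\le C\av\cN^{1/2}$. Counting coefficients gives
\begin{equation}\label{eq:Snorm}
\|S_P^*\Omega\|^2\le CL^3P^{-1}(k^2P)^2(k\delta_P)^{-2}=C\eta_PL^3 .
\end{equation}
The function $y(\tau)=\av\cN_\tau$ satisfies $y(0)=y'(0)=0$. By \eqref{eq:comm},
\[
y''=8\av{[S,S^*]}_\tau\le8\|S^*\Omega\|^2+Cy .
\]
Gronwall's lemma yields
\begin{equation}\label{eq:N}
\av\cN_\tau\le Ck^{3/2}L^3 .
\end{equation}
By \eqref{eq:block}, it follows that $\|b\Psi_1\|_v^2\le Ck^{3/2}\av\cN_1\le CN$.

For $A=U$ and $A=W$, equations \eqref{eq:comm}, \eqref{eq:derivs}, and \eqref{eq:N} give
\[
\frac{\dd}{\dd\tau}\av A_\tau=-\av{[A,S^*]}_\tau=-\av{\Omega,AS^*\Omega}+O(N).
\]
Also $\frac{\dd}{\dd\tau}\av\bH_\tau=-2\re\av U_\tau$. Therefore
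\begin{equation}\label{eq:main}
\av\bH_1+2\re\av W_1=\av{\Omega,US^*\Omega}-2\av{\Omega,WS^*\Omega}+O(N).
\end{equation}
Both vacuum expectations have the form \eqref{eq:second} with $\omega=e$. Their exchange parts are $O(N)$ by \eqref{eq:exch}.

In their direct parts, the cutoffs matter only if some mode lies within $2\delta_P$ of the Fermi sphere. For fixed $p$, the pairs containing such a mode have measure at most $Ck^2\delta_P$. By \eqref{eq:lune}, removing the cutoffs changes the direct parts by at most
\[
CL^3\sum_PP^{-1}\cdot k^2\delta_P\cdot k\le CN .
\]
By \eqref{eq:log}, each vacuum expectation is thus $Na_q\log k+O(N)$. The right side of \eqref{eq:main} equals $-Na_q\log k+O(N)$.

\subsection{The Coulomb tail}
\begin{lemma}\label{lem:D}
$\|D\Psi_1\|_v^2\le CN$.
\end{lemma}
\begin{proof}
We have
\[
D_p=\sum_{r,r+p\notin B}c_r^*c_{r+p}-\sum_{h,h+p\in B}c_{h+p}^*c_h,
\]
so $D_p\Omega=0$. Differentiating $e^{-\tau(S-S^*)}D_p\Psi_\tau$ gives
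\[
\|D\Psi_1\|_v\le\int_0^1\|[D,S-S^*]\Psi_\tau\|_v\,\dd\tau .
\]
Since $\sum_P\eta_P\le Ck^{3/2}$, it suffices to prove, for $\Psi=\Psi_\tau$,
\begin{equation}\label{eq:claim}
\|[D,S_P]\Psi\|_v^2+\|[D,S_P^*]\Psi\|_v^2\le C\eta_P^2L^3 .
\end{equation}
Note that $[D_p,S_P^*]=-[D_{-p},S_P]^*$.

\emph{Momenta $|p|\ge\delta_P/4$.} We have
\[
[D_p,S_P]=-\sum_{r,r+p\notin B}c_{r+p}\partial_rS_P+\sum_{h,h+p\in B}c_h\partial_{h+p}S_P .
\]
For $|p|\le2R\le6k$, the single factors $c_m$ involve only modes within $3P+2R$ of the Fermi sphere. Each sum is a Fourier coefficient of a product of two fields. One is a field $c_s(\cdot,x)$ of squared norm at most $Ck^2(P+R)$; the other is the Fourier transform of $r\mapsto\partial_rS_P$. Parseval's identity gives
\begin{multline*}
L^{-3}\sum_{|p|\le2R}\bigl(\|[D_p,S_P]\Psi\|^2+\|[D_p,S_P^*]\Psi\|^2\bigr)\\
\le Ck^2(P+R)\sum_r\bigl(\|\partial_rS_P\Psi\|^2+\|(\partial_rS_P)^*\Psi\|^2\bigr).
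\end{multline*}
The last sum is at most $C\eta_PL^3$. This follows from \eqref{eq:anti} with $\omega=1$, from \eqref{eq:derivs}--\eqref{eq:N}, and from $P^3\ge k^{3/2}$. Multiply by $CR^{-2}$ and sum over dyadic $R\ge\delta_P/4$. The result is at most $C\eta_P^2L^3$.

\emph{Momenta $|p|<\delta_P/4$.} Write $S_P=\int_0^\infty U_P^t\,\dd t$ as in Lemma~\ref{lem:block}. Let $f$ and $g$ be the inner and outer parts of $\chi_Pe^{-te}$, and use \eqref{eq:xspace} with $b'=b$. A shift by $p$ does not move their supports across the Fermi sphere. Hence $[D_p,b(x)]=e^{-ip\cdot x}\beta(p,x)$, where
\[
\beta(\xi,x)=\sum_s\bigl[c_s(f(\cdot+\xi),x)\,c_s(g,x)-c_s(f,x)\,c_s(g(\cdot-\xi),x)\bigr].
\]
Neutrality of the pair is expressed by $\beta(0,x)=0$. On the support of $\chi_P$ we have $e\ge k\delta_P/2$ and $|\nabla e|\le2k$. Thus
\[
\|\partial_\xi^\alpha\beta(\xi,x)\|\le C\delta_P^{-|\alpha|}k^2P\,e^{-ctk\delta_P}\qquad(|\xi|\le\delta_P/4,\ |\alpha|\le3).
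\]
The operators $b$, $\beta$, and $\phi$ commute with each other, and $w$ is even. Therefore
\[
[D_p,U_P^t]\Psi=F_p(p),\qquad F_p(\xi)=\int e^{-ip\cdot x}\beta(\xi,x)\phi(x)\Psi\,\dd x .
\]
Since $F_p(0)=0$, Sobolev's inequality in $\xi$ gives
\[
\frac{\|F_p(p)\|^2}{|p|^2}\le\sup_{|\xi|\le\delta_P/4}\|\nabla F_p(\xi)\|^2\le C\sum_{1\le|\alpha|\le3}\delta_P^{2|\alpha|-5}\int_{|\xi|\le\delta_P/4}\|\partial^\alpha F_p(\xi)\|^2\,\dd\xi .
\]
Sum over $p$ and use Parseval's identity at fixed $\xi$. We obtain
\[
L^{-3}\sum_{0<|p|<\delta_P/4}\hat v(p)\|[D_p,U_P^t]\Psi\|^2\le C\delta_P^{-2}(k^2P)^2e^{-2ctk\delta_P}\int\|\phi(x)\Psi\|^2\,\dd x .
\]
The same bound holds for $(U_P^t)^*$, with $\phi^*$ in place of $\phi$. From \eqref{eq:block}, \eqref{eq:N}, and $[b_p[f,g],b_p[f,g]^*]\le\#B_p$,
\[
\int\bigl(\|\phi(x)\Psi\|^2+\|\phi(x)^*\Psi\|^2\bigr)\dd x\le Ck^2P^{-3}\av\cN+Ck^2L^3\le Ck^2L^3 .
\]
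Take square roots and integrate over $t$. The result is at most
\[
C\delta_P^{-1}\cdot k^2P\cdot(k\delta_P)^{-1}\cdot kL^{3/2}=C\eta_PL^{3/2}.
\]
This proves \eqref{eq:claim}.
\end{proof}

Inserting these estimates into \eqref{eq:up} gives $e_{\rm Q}\le e_0-a_q\log k+C$. Together with Section~\ref{sec:lower}, this proves Theorem~\ref{thm:Q}.

\section{A four-electron counterexample}
We now prove Theorem~\ref{thm:ex}. After scaling, $Z^{-2}E_{\rm Q}$ and $Z^{-2}E_{\rm M}$ are the energies for electron repulsion $\varepsilon/|x-y|$, where $\varepsilon=1/Z$, and for
\[
h=-\tfrac12\Delta-|x-R_+|^{-1}-|x-R_-|^{-1},\qquad R_\pm=(0,0,\pm R/2).
\]

We use the standard double-well description of $h$ for large $R$, which follows from~\cite{MS} and Agmon's estimates~\cite{Ag}. The two lowest eigenvalues differ by $O(e^{-cR})$. If $\mu$ is the larger one, the rest of the spectrum lies above $\mu+c$. The corresponding rank-two projection $\Pi$ has a real, axially symmetric orthonormal basis $\varphi_\pm$ with $\|e^{c|x-R_\pm|}\varphi_\pm\|_{H^1}\le C$. The translates $\varphi_\pm(\cdot+R_\pm)$ converge in $L^2$ to the hydrogen ground state. Here $C$ and $c$ do not depend on $R$.

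Put $Q=1-\Pi$ and $u=2(\varphi_+^2+\varphi_-^2)*|x|^{-1}$, which is bounded. Define
\[
F_{ij}(x,y)=\frac{\varphi_i(x)\varphi_j(y)}{|x-y|},\qquad K=F_{++}+F_{--},\qquad G=(h_x+h_y-2\mu)^{-1}Q\otimes Q .
\]
By Hardy's inequality, $\|F_{ij}\|_2\le C$. Regarding $K$ also as an integral operator, let
\[
\mathcal S=2\|(h-\mu)^{-1/2}Q(u-K)\Pi\|_{\rm HS}^2 .
\]
Let $\cE_\varepsilon$ be the energy of the determinant that fills $\Pi$ with both spins.

\subsection{The two energies to second order}
This determinant is the simple, isolated ground state at $\varepsilon=0$, and the repulsion is relatively bounded. Second-order perturbation theory~\cite{Ka}, split into single and double excitations, gives
\begin{equation}\label{eq:MP2}
Z^{-2}E_{\rm Q}=\cE_\varepsilon-\varepsilon^2\Bigl(\mathcal S+\sum_{i,j}\av{F_{ij},G(2F_{ij}-F_{ji})}+O(e^{-cR})\Bigr)+O_R(\varepsilon^3).
\end{equation}
We have replaced both occupied eigenvalues by $\mu$ in the denominators, which causes the error $O(e^{-cR})$. After this replacement, the sums do not depend on the choice of a real orthonormal basis for $\Pi$.

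\begin{lemma}\label{lem:M2}
$Z^{-2}E_{\rm M}\ge\cE_\varepsilon-\varepsilon^2\bigl(\mathcal S+\av{K,GK}\bigr)-O_R(\varepsilon^3)$.
\end{lemma}
\begin{proof}
Extend all operators trivially to spin. For an admissible $\gamma$, put
\[
A=\sqrt\gamma,\qquad \Xi=A-\Pi,\qquad t=\|(h-\mu)^{1/2}QA\|_{\rm HS}.
\]
Since $\tr\gamma=\tr\Pi$ and $\gamma\le1$, we have $\tr h(\gamma-\Pi)\ge t^2$. Moreover $0\le\Pi(1-A)\Pi\le\Pi(1-\gamma)\Pi$, and the last operator has trace $\tr Q\gamma\le Ct^2$. Hence
\[
\|\Pi\Xi\Pi\|_1\le Ct^2,\qquad \|\Xi\|_{\rm HS}+\|\nabla\Xi\|_{\rm HS}\le Ct .
\]
Hardy's inequality then gives $X(\Xi)\le Ct^2$.

The direct energy is convex, so it lies above its tangent at $\Pi$. Use
\[
\gamma-\Pi=\Pi\Xi+\Xi\Pi+\Xi^2,\qquad X(A)=X(\Pi)+\tr K\Xi+X(\Xi).
\]
The M\"uller energy of $\gamma$ is therefore at least
\[
\cE_\varepsilon+(1-C\varepsilon)t^2+2\varepsilon\re\tr\bigl((u-K)QA\Pi\bigr)-\varepsilon\tr(KQAQ).
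\]
Viewing $QAQ$ as a kernel, we have
\[
t^2=\|(h-\mu)^{1/2}QA\Pi\|_{\rm HS}^2+\tfrac12\av{QAQ,(h_x+h_y-2\mu)QAQ}.
\]
Minimize freely over $QA\Pi$ and $QAQ$, and sum over the two spin components. This gives the lower bound $\cE_\varepsilon-\varepsilon^2(1-C\varepsilon)^{-1}(\mathcal S+\av{K,GK})$.
\end{proof}

\subsection{The missing van der Waals term}
Subtract \eqref{eq:MP2} from Lemma~\ref{lem:M2}. The term $\mathcal S$ and the single-center terms cancel, leaving
\begin{equation}\label{eq:diff}
E_{\rm M}-E_{\rm Q}\ge4\av{F_{+-},GF_{+-}}-2\av{F_{+-},GF_{-+}}-2\av{F_{++},GF_{--}}-Ce^{-cR}-C_R/Z .
\end{equation}

The second and third terms are exponentially small, by the Combes--Thomas argument~\cite{CT}. Indeed, $\tilde h=h-\mu+\Pi\ge c$ and $G=(\tilde h_x+\tilde h_y)^{-1}Q\otimes Q$. Conjugation by $e^{\alpha x_3}$ changes $\Pi$ and the real part of $\tilde h$ by $O(\alpha)$ in norm, uniformly in $R$. So $\|e^{\alpha x_3}Ge^{-\alpha x_3}\|\le C$ for a small fixed $\alpha>0$. Also $\|e^{\mp\alpha x_3}F_{\pm j}\|_2\le Ce^{-\alpha R/2}$. Both terms are thus $O(e^{-\alpha R})$.

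For the first term we use a dipole test function, in the spirit of Lieb and Thirring~\cite{LT}:
\[
T(x,y)=x_1\varphi_+(x)\,y_1\varphi_-(y).
\]
It is odd in $x_1$ and in $y_1$, so it lies in the range of $Q\otimes Q$. Its energy $\av{T,(h_x+h_y-2\mu)T}$ is bounded uniformly in $R$. With $\bar y=(-y_1,y_2,y_3)$,
\[
\av{T,F_{+-}}=2\iint_{x_1,y_1>0}x_1y_1\,\varphi_+(x)^2\varphi_-(y)^2\Bigl(\frac1{|x-y|}-\frac1{|x-\bar y|}\Bigr)\dd x\,\dd y .
\]
The last factor is positive. It is at least $cx_1y_1R^{-3}$ when $|x-R_+|\le1$ and $|y-R_-|\le1$. Hence $\av{T,F_{+-}}\ge cR^{-3}$, and Schwarz's inequality gives $\av{F_{+-},GF_{+-}}\ge cR^{-6}$.

Choosing first $R$ and then $Z$ large in \eqref{eq:diff} proves Theorem~\ref{thm:ex}.

\section{Comparison of the energies and scope}
Table~\ref{tab} collects the results for jellium. No entry involves a symmetry restriction or an unproved benchmark.

\begin{table}[ht]
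\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{lll}
\toprule
Model & Gain per particle over the Fermi sea & Result\\
\midrule
M\"uller & $\frac3{4\pi^2}\log(4\pi k)-\frac7{8\pi^2}-\frac16+O(k^{-1}\log^3k)$ & Theorem~\ref{thm:M}\\
CHF & $C_*k^2e^{-\pi^{3/2}\sqrt k}(1+o(1))$ & Theorem~\ref{thm:CHF}\\
Quantum gas & $\frac{q(1-\log2)}{2\pi^2}\log k+O(1)$ & Theorem~\ref{thm:Q}\\
\bottomrule
\end{tabular}
\caption{High-density correlation energies in Hartree units.}\label{tab}
\end{table}

For physical electrons, the M\"uller gain in dense jellium is asymptotically $3/(4(1-\log2))\approx2.44$ times the quantum gain. Theorem~\ref{thm:ex} shows that this ordering does not come from a general inequality.

Several questions are not settled here. Theorem~\ref{thm:Q} concerns periodic jellium with closed shells, and it does not identify the constant term predicted in~\cite{GB}. Corollary~\ref{cor} says nothing about intermediate densities. The counterexample is a highly charged ion, so the lower-bound conjecture remains open for neutral atoms and molecules. We also do not claim that the exponent in \eqref{eq:CHF} is sharp for Hartree--Fock theory.

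\end{document}
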